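\documentclass[12pt]{amsart}
\usepackage{amsfonts, amssymb, hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sG}{{\sf G}}
\newcommand{\sB}{{\sf B}}
\newcommand{\sP}{{\sf P}}
\newcommand{\sT}{{\sf T}}
\newcommand{\sN}{{\sf N}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\mC}{\mathrm{mC}}
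\newcommand{\gr}{\mathrm{gr}}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ch}{Ch}

\begin{document}
\pagestyle{plain}

\title{Equivariant $K$-theory of flag varieties:\\ positivity for motivic Segre classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A.~Knutson--P.~Zinn-Justin showed that the puzzle rules for equivariant $K$-theory
are limits of formulas for multiplying \emph{motivic Segre classes}. In the
equivariant setting, they obtained positivity for flags with at most two steps. We
prove positivity for every flag variety of every Lie type, by identifying the
coefficients as Hodge numbers. The two positivity theorems of
D.~Anderson--S.~Griffeth--E.~Miller for structure coefficients are the extreme terms
of this result.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

A.~Knutson--R.~Vakil \cite[$\mathsection$5]{CV} proposed that the puzzles of
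\cite{KT}, with two more pieces, compute the torus-equivariant $K$-theory of
Grassmannians. O.~Pechenik--A.~Yong \cite{PY} proved a corrected form of this rule.
It exhibits, term by term, the positivity that D.~Anderson--S.~Griffeth--E.~Miller
\cite{AGM} established for all flag varieties, after work of W.~Graham \cite{Graham}
and M.~Brion \cite{Brion}. Positive rules in equivariant $K$-theory are now also
known for two-step flags \cite{KZJ1}, for separated descents \cite{KZJ3}, and for
Pieri products \cite{FGLX}.

A.~Knutson--P.~Zinn-Justin \cite{KZJ2} found that puzzles naturally carry one more
parameter $q$. At general $q$ they multiply \emph{motivic Segre classes}, a
renormalization of the $K$-theoretic stable basis of the cotangent bundle; see also
\cite{Gandhi}. Schubert calculus is the limit $q\to0$. The formulas of \cite{KZJ2}
cover type $A$ flags with at most four steps. They are positive for up to two steps
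equivariantly, and for up to three steps nonequivariantly. For general flag
varieties, J.~Sch\"urmann--C.~Simpson--B.~Wang \cite{SSW} proved the sign rule
conjectured in \cite{KZJ2} for the nonequivariant, cohomological limit.

We prove positivity with $q$ and all equivariant parameters present, for an
arbitrary flag variety.

\subsection{The positivity problem}
\label{sec:problem}

Let $\sG$ be a complex semisimple group of adjoint type, with opposite Borel
subgroups $\sB,\sB^-$ meeting in the torus $\sT$. Let $\sN$ be the unipotent radical
of $\sB$. The weights of its Lie algebra are the positive roots $\Phi^+$, and
$\alpha_1,\dots,\alpha_k$ are the simple ones. Fix a parabolic subgroup
$\sP\supseteq\sB$ and put $X=\sG/\sP$ and $d=\dim X$. Minimal coset representatives
$w$ in the Weyl group index the {\bf Schubert cells} $X_w^\circ=\sB w\sP/\sP$, of
dimension $\ell(w)$, and the {\bf opposite cells} $X^w_\circ=\sB^-w\sP/\sP$, of
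codimension $\ell(w)$. Their closures are $X_w$ and $X^w$. We write
$e^\gamma\in K_\sT({\rm pt})$ for the class of a character $\gamma$, and
$\NN=\ZZ_{\geq0}$.

For a smooth variety $Z$, set $\lambda_Z:=\sum_p(-q)^p[\Omega^p_Z]$. Let
$U\subseteq X$ be a smooth, irreducible, locally closed $\sT$-stable subvariety.
Choose a smooth projective equivariant compactification $\overline U$ whose boundary
$D$ is a simple normal crossing divisor, and such that the inclusion extends to
$\rho:\overline U\to X$. The classes
\[
\mC(U):=\rho_*\sum_p(-q)^p[\Omega^p_{\overline U}(\log D)(-D)],
\qquad
\mC_*(U):=\rho_*\sum_p(-q)^p[\Omega^p_{\overline U}(\log D)]
\]
in $K_\sT(X)[q]$ do not depend on this choice. The first is the {\bf motivic Chern
class} of \cite{BSY,FRW,AMSS}, with $y=-q$. Let
\[
\Lambda:=K_\sT({\rm pt})[q]\bigl[(1-qe^{\pm\alpha})^{-1}:\alpha\in\Phi^+\bigr].
\]
Multiplication by $\lambda_X$ is triangular in the Schubert basis, and its diagonal
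entries are products of factors $1-qe^{\pm\alpha}$. Hence $\lambda_X$ is a unit of
$K_\sT(X)\otimes\Lambda$. The {\bf motivic Segre classes}
\[
S^u:=\mC_*(X^u_\circ)/\lambda_X
\]
form a $\Lambda$-basis of this ring. Up to normalization they are the classes of
\cite{KZJ2}, whose $q^2$ is our $q$. Define $c_{u,v}^w\in\Lambda$ by
\[
S^u\cdot S^v=\sum_w c_{u,v}^w\,S^w,
\qquad\text{and set}\qquad r:=\ell(w)-\ell(u)-\ell(v).
\]
Schubert varieties have rational singularities, so $S^u$ becomes $[\cO_{X^u}]$ at
$q=0$. Thus $c_{u,v}^w$ deforms the structure coefficient $K_{u,v}^w$ of the
structure sheaf basis, which for Grassmannians is the subject of \cite{PY}. We write
$\widetilde K_{u,v}^w$ for the structure coefficients of the ideal sheaf basis
$[\cO_{X^u}(-\partial X^u)]$.

Positivity will be measured in the variables
\[
z_\alpha:=\frac{e^{-\alpha}-1}{1-qe^{-\alpha}}\qquad(\alpha\in\Phi^+).
\]
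They satisfy
\begin{equation}
\label{eqn:weights}
1+qz_\alpha=\frac{1-q}{1-qe^{-\alpha}}
\qquad\text{and}\qquad
1+z_\alpha=e^{-\alpha}(1+qz_\alpha).
\end{equation}
Up to sign and a power of $q^{1/2}$, these three functions are the nonconstant
entries of the $R$-matrix in \cite[$\mathsection$2]{KZJ2}. Put $z_i:=z_{\alpha_i}$.
The substitution $e^{-\alpha_i}=(1+z_i)/(1+qz_i)$ embeds $\Lambda$ in
$\ZZ[q,(1-q)^{-1}][[z_1,\dots,z_k]]$. For $m\in\NN^k$, let $z^m:=\prod_i z_i^{m_i}$
and $|m|:=\sum_i m_i$.

\begin{example}
\label{exa:P1}
Let $X=\PP^1$, with Weyl group $\{{\rm id},s\}$, and put $z=z_1$. The class $S^s$ is
supported at one point, where it restricts to $-z$. Also $S^{\rm id}=1-qS^s$.
Therefore
\[
S^sS^s=-z\,S^s,\qquad
S^{\rm id}S^s=(1+qz)\,S^s,\qquad
S^{\rm id}S^{\rm id}=S^{\rm id}-(q+q^2z)\,S^s.
\]
Each coefficient is $(-1)^r$ times an element of $\NN[q,z]$.\qed
\end{example}

\subsection{The positivity theorems}

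The signs of Example~\ref{exa:P1} persist in general.

\begin{theorem}
\label{thm:main}
For every $\sG/\sP$ and all $u,v,w$,
\[
(-1)^r c_{u,v}^w=\sum_{m\in\NN^k}a_m(q)\,z^m
\qquad\text{with}\qquad a_m(q)\in\NN[q].
\]
Each $a_m$ is the Hodge polynomial $\sum_p\dim{\rm Gr}_F^pH_m\,q^p$ of a mixed Hodge
structure $H_m$, and has degree at most $r+|m|$. Its coefficients of $q^0$ and
$q^{r+|m|}$ are the coefficients of $\prod_i(e^{-\alpha_i}-1)^{m_i}$ in
$(-1)^rK_{u,v}^w$ and $(-1)^r\widetilde K_{u,v}^w$, respectively.
\end{theorem}

Using all positive roots, we also obtain a finite positive expression.

\begin{theorem}
\label{thm:finite}
For every $\sG/\sP$ and all $u,v,w$, there are $p_{I,J,\gamma}\in\NN[q]$ such that
\begin{equation}
\label{eqn:finite}
(-1)^r c_{u,v}^w=\sum_{I,J,\gamma}p_{I,J,\gamma}(q)\;e^{-\gamma}
\prod_{\alpha\in I}z_\alpha\prod_{\alpha\in J}(1+qz_\alpha).
\end{equation}
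Here $I,J$ are disjoint subsets of $\Phi^+$, and $\gamma$ runs over the elements of
the root lattice of the form $\sum_{\alpha\in J}\theta_\alpha\alpha$ with
$0<\theta_\alpha<1$. In type $A$, there are $p_I\in\NN[q]$ such that
\begin{equation}
\label{eqn:typeA}
(-1)^r c_{u,v}^w=\sum_{I\subseteq\Phi^+}p_I(q)\prod_{\alpha\in I}z_\alpha .
\end{equation}
\end{theorem}

The same proofs apply to many other subvarieties, such as torus orbits and open
positroid varieties.

\begin{theorem}
\label{thm:subvariety}
Let $U\subseteq X$ be a smooth, irreducible, locally closed $\sT$-stable subvariety
that is affine. Write $\mC(U)=\sum_v c_U^v\,\mC(X_v^\circ)$. Then
$(-1)^{\dim U-\ell(v)}c_U^v$ lies in $\NN[q][[z_1,\dots,z_k]]$. It has an expression
of the form \eqref{eqn:finite}, and in type $A$ one of the form \eqref{eqn:typeA}.
\end{theorem}

Some comments are in order. First, the two extreme coefficients in
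Theorem~\ref{thm:main} give the positivity of $K_{u,v}^w$ and
$\widetilde K_{u,v}^w$ proved in \cite{AGM}. The case $m=0$, $q=1$ is the sign rule
of \cite{SSW}; see Section~\ref{sec:special}. To our knowledge, the intermediate
coefficients had been treated only in cases where a positive formula was available.
Second, in type $A_{n-1}$ the positive roots index the positions of an equivariant
piece in a triangle of side $n$. At $q=0$, the weight $1-t_a/t_b$ of that piece is
$-z_\alpha$. Thus \eqref{eqn:typeA} has the shape of a positive puzzle rule, for any
number of steps. It shows in particular that the three- and four-step state sums of
\cite{KZJ2} are positive in total. Third, we do not obtain a tiling rule. Our
coefficients are dimensions of vector spaces, and a combinatorial description of
them remains open.

The proof has three parts. Section~\ref{sec:formula} realizes $(-1)^rc_{u,v}^w$ as
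the generating series of the Hodge filtration of a \emph{single} mixed Hodge module
on $\sN$. The vanishing behind this comes from playing two affine sets against each
other, as in A.~Beilinson's basic lemma \cite{Beilinson}; perverse sheaves and the
affineness of cells are also central to \cite{SSW}. Section~\ref{sec:main} extracts
coefficients on products of projective spaces, an idea taken from \cite{AGM}.
Section~\ref{sec:finite} instead degenerates the module one positive root at a time,
in the spirit of the degenerations of \cite{CV,Knutson}.

\section{A Hodge-theoretic formula for $c_{u,v}^w$}
\label{sec:formula}

\subsection{Hodge series}

We collect what we need from M.~Saito's theory \cite{Saito88,Saito90}; see
\cite{Schnell} for a survey. A {\bf module} on a smooth variety $Z$ will mean an
algebraic mixed Hodge module $M$. It has an underlying perverse sheaf, and an
underlying left $\cD_Z$-module $\cM$ with a good filtration $F_\bullet$. We index so
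that $\QQ_Z[\dim Z]$ corresponds to $\cM=\cO_Z=\gr^F_0\cM$. Verdier duality is
denoted $\DD$.

If $\sT$ acts on $Z$, an {\bf equivariant} module is one with an isomorphism between
its two pullbacks to $\sT\times Z$ that satisfies the cocycle condition; cf.\
T.~Tanisaki \cite{Tanisaki}. Then each $F_p\cM$ is an equivariant coherent sheaf,
and ${\rm Lie}\,\sT$ acts on $\cM$ through the corresponding vector fields. The
{\bf Hodge series} of $M$ is
\[
s(M):=\sum_p[\gr^F_p\cM]\,q^{-p}\in K_\sT(Z)((q^{-1})).
\]
We regard $\Lambda$ as a subring of $K_\sT({\rm pt})((q^{-1}))$ by expanding at
$q=\infty$. The graded de Rham complex $\gr^F_{-p}\DR M$ has the term
$\Omega^j_Z\otimes\gr^F_{j-p}\cM$ in degree $j-\dim Z$. Hence
\begin{equation}
\label{eqn:DR}
\sum_p[\gr^F_{-p}\DR M]\,q^p=(-1)^{\dim Z}\lambda_Z\,s(M).
\end{equation}
The top coefficient of $\lambda_Z$ is $\pm[\omega_Z]$, so $\lambda_Z$ is a unit of
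$K_\sT(Z)((q^{-1}))$.

The constructions below commute with smooth pullback. They therefore hold
equivariantly when the data are equivariant. We also use them with no group acting.

\begin{itemize}
\item[(H.1)] The external product carries the tensor product filtration
\cite[$\mathsection$2.17]{Saito90}. So $s(M_1\boxtimes M_2)=s(M_1)\boxtimes s(M_2)$.

\item[(H.2)] Call a morphism $f:Z'\to Z$ of smooth varieties {\bf transverse to $M$}
if it is transverse to all strata of a Whitney stratification for which $M$ is
constructible. Such an $f$ is noncharacteristic. Then
$f^\circ M:=f^*M[\dim Z'-\dim Z]$ is a module with filtration $f^*F_p\cM$, and
$\gr^F\cM$ has no higher derived pullbacks (\cite[$\mathsection$3.5]{Saito88},
\cite[Lemma~2.25]{Saito90}). So $s(f^\circ M)=f^*s(M)$. Moreover
$\DD f^\circ M\cong f^\circ\DD M$ as perverse sheaves
\cite[Proposition~5.4.13]{KS}.

\item[(H.3)] The functor $\gr^F\DR$ commutes with proper pushforward
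\cite[$\mathsection$2.3.7]{Saito88}. Let $Z$ be smooth and projective, let $Y$ be
smooth, and let $\pi:Y\times Z\to Y$ be the projection. If $M$ and $\pi_*M$ are both
modules, then \eqref{eqn:DR} gives
$s(\pi_*M)=(-1)^{\dim Z}\pi_*(\lambda_Z\,s(M))$.

\item[(H.4)] Let $j:U\to Z$ embed a smooth affine variety as a locally closed
subvariety of codimension $c$ in a smooth projective variety. Then
$\Delta(U):=j_!\QQ_U[\dim U]$ and $\nabla(U):=j_*\QQ_U[\dim U]$ are modules, whose
perverse sheaves are Verdier dual. Their graded de Rham complexes are computed by
logarithmic forms \cite[$\mathsection$3.11]{Saito90}. By \eqref{eqn:DR},
\[
s(\Delta(U))=(-1)^c\,\mC(U)/\lambda_Z,\qquad
s(\nabla(U))=(-1)^c\,\mC_*(U)/\lambda_Z .
\]
\end{itemize}

If the diagonal $\delta:Z\to Z\times Z$ is transverse to $M_1\boxtimes M_2$, put
$M_1\odot M_2:=\delta^\circ(M_1\boxtimes M_2)$. This is a shift of the tensor
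product, and its Hodge series is $s(M_1)s(M_2)$. A module on a point is a mixed Hodge
structure $H$, and then $s(H)=\sum_p\dim{\rm Gr}_F^pH\,q^p$.

\subsection{Two affine sets}

We use Artin vanishing in the following form \cite[Corollaire~4.1.2]{BBD}: if $g$ is
an affine morphism and $L$ is perverse, then $g_!L$ lies in perverse degrees $\geq0$.

\begin{lemma}
\label{lemma:twoaffine}
Let $Y,Z,\pi$ be as in {\rm(H.3)}, and let $M_1,M_2$ be modules on $Z$. Suppose the
stalks of $M_1$ vanish outside a locally closed subset $U_1$, and those of $\DD M_2$
vanish outside a locally closed subset $U_2$. Let
$f=(f_1,f_2):Y\times Z\to Z\times Z$ be transverse to $M_1\boxtimes M_2$. If
$f_1^{-1}(U_1)$ and $f_2^{-1}(U_2)$ are affine, then
$\pi_*f^\circ(M_1\boxtimes M_2)$ is a module.
\end{lemma}

\begin{proof}
Put $L=f^\circ(M_1\boxtimes M_2)$. It suffices to show that $\pi_*L$ is perverse.
Let $j$ be the inclusion of $f_1^{-1}(U_1)$. The stalks of $L$ vanish outside this
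set, so $L=j_!j^*L$. The set is open in its closure, and that closure contains the
support of $L$. Hence $j^*L$ is perverse. Since $\pi$ is proper,
$\pi_*L=(\pi j)_!\,j^*L$. The morphism $\pi j$ is affine, so $\pi_*L$ lies in
perverse degrees $\geq0$.

By (H.2), $\DD L\cong f^\circ(\DD M_1\boxtimes\DD M_2)$, and its stalks vanish
outside $f_2^{-1}(U_2)$. The same argument places $\pi_*\DD L=\DD\pi_*L$ in perverse
degrees $\geq0$. Therefore $\pi_*L$ also lies in perverse degrees $\leq0$.
\end{proof}

Put $\Delta_w:=\Delta(X_w^\circ)$ and $\nabla^u:=\nabla(X^u_\circ)$. By (H.4),
\begin{equation}
\label{eqn:cells}
s(\Delta_w)=(-1)^{d-\ell(w)}\,\mC(X_w^\circ)/\lambda_X,\qquad
s(\nabla^u)=(-1)^{\ell(u)}S^u .
\end{equation}
These modules are constructible for the Whitney stratifications by $\sB$-orbits and
by $\sB^-$-orbits, respectively. Since
${\rm Lie}\,\sN+{\rm Lie}\,\sB^-={\rm Lie}\,\sG$, every $\sN$-orbit is transverse to
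every $\sB^-$-orbit. So $\Delta_w\odot\nabla^u$ is defined.

Let $\chi$ denote pushforward to a point in $K$-theory. The next statement is known
\cite{AMSS,MNS}. We include a short proof to fix normalizations.

\begin{proposition}
\label{prop:dual}
$\chi\bigl(\mC(X_w^\circ)\cdot S^u\bigr)=\delta_{u,w}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lemma:twoaffine}, the cohomology of $\Delta_w\odot\nabla^u$ is a single
mixed Hodge structure $H$. By (H.3) and \eqref{eqn:cells}, the pairing equals
$(-1)^{\ell(w)-\ell(u)}s(H)$. On a complex variety, Verdier duality preserves the
Euler characteristics of stalks. Hence $\dim H$ is, up to sign, the topological Euler
characteristic of $X_w^\circ\cap X^u_\circ$. If $u\neq w$, this variety has no
$\sT$-fixed point, so $H=0$. If $u=w$, then $X_w\cap X^w$ is a single point, lying in
both cells. Thus $H=\QQ$ and $s(H)=1$.
\end{proof}

Consequently $\{S^u\}$ and $\{\mC(X_w^\circ)\}$ are dual $\Lambda$-bases, and
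\begin{equation}
\label{eqn:pairings}
c_{u,v}^w=\chi\bigl(\mC(X_w^\circ)\,S^uS^v\bigr),\qquad
c_U^v=\chi\bigl(\mC(U)\,S^v\bigr).
\end{equation}

\subsection{The module on $\sN$}

Let $\sT$ act on $\sN$ by conjugation. The product of the root subgroups identifies
$\sN$ with the representation $\bigoplus_{\alpha\in\Phi^+}\CC_\alpha$. Restriction to
$1\in\sN$ identifies $K_\sT(\sN)$ with $K_\sT({\rm pt})$, and $K_\sT(\sN\times X)$
with $K_\sT(X)$. Call an element of $\Lambda$ {\bf realizable} if it equals $s(\cF)$
for some equivariant module $\cF$ on $\sN$.

\begin{theorem}
\label{thm:realizable}
The elements $(-1)^rc_{u,v}^w$ and $(-1)^{\dim U-\ell(v)}c_U^v$ are realizable.
\end{theorem}

\begin{proof}
Let $M$ be an equivariant module on $X$ whose stalks vanish outside an affine locally
closed subset $U_1$. Consider the equivariant map
\[
f:\sN\times X\to X\times X,\qquad f(n,x)=(x,\,n^{-1}x).
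\]
Its first component is a submersion. Varying $n$ with $x$ fixed leaves the first
component constant and sweeps out the $\sN$-orbit of the second. That orbit is
transverse to all opposite cells. Hence $f$ is transverse to
$\Sigma\times X^{v'}_\circ$ for every smooth $\Sigma\subseteq X$ and every $v'$. In
particular $f$ is transverse to $M\boxtimes\nabla^v$.

The sets $f_1^{-1}(U_1)=\sN\times U_1$ and
$f_2^{-1}(X^v_\circ)\cong\sN\times X^v_\circ$ are affine. By
Lemma~\ref{lemma:twoaffine},
\[
\cF:=\pi_*f^\circ(M\boxtimes\nabla^v)
\]
is a module on $\sN$, and it is equivariant. On $\{1\}\times X$ the map $f$ is the
diagonal. So (H.1)--(H.3) and \eqref{eqn:cells} give
\[
s(\cF)=(-1)^{d+\ell(v)}\,\chi\bigl(\lambda_X\,s(M)\,S^v\bigr).
\]

Take $M=\Delta_w\odot\nabla^u$ and $U_1=X_w^\circ$. Then
$\lambda_Xs(M)=(-1)^{d-\ell(w)+\ell(u)}\mC(X_w^\circ)S^u$, and \eqref{eqn:pairings}
gives $s(\cF)=(-1)^rc_{u,v}^w$. Taking $M=\Delta(U)$ and $U_1=U$ gives
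$s(\cF)=(-1)^{\dim U-\ell(v)}c_U^v$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}: extracting coefficients}
\label{sec:main}

\subsection{Construction of $H_m$}

\begin{proposition}
\label{prop:series}
Let $c\in\Lambda$ be realizable, and expand $c=\sum_ma_m(q)z^m$. Then each $a_m$ is
the Hodge polynomial of a mixed Hodge structure, and $a_m\in\NN[q]$.
\end{proposition}

Write $c=s(\cF)$ and fix $m$. Let $Z=\prod_i\PP^{m_i}$. Let $\cO_i(1)$ be the
hyperplane bundle of the $i$th factor, and put $x_i=[\cO_i(-1)]$. Since $\sG$ is
adjoint, the simple roots identify $\sT$ with $(\CC^*)^k$. Thus
$E=\prod_i(\CC^{m_i+1}\setminus0)$ is a principal $\sT$-bundle over $Z$. We choose
the action so that the character $\alpha_i$ induces $\cO_i(1)$. This gives a ring map
$K_\sT({\rm pt})\to K(Z)$ with $e^{-\alpha_i}\mapsto x_i$, which we denote by a bar.
Note that $\bar z_i=(x_i-1)/(1-qx_i)$ satisfies $\bar z_i^{\,m_i+1}=0$. Hence
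\begin{equation}
\label{eqn:cbar}
\bar c=\sum_{m'\leq m}a_{m'}(q)\,\bar z^{\,m'}\quad\text{in }K(Z)((q^{-1})),
\end{equation}
where $m'\le m$ is meant componentwise.

\begin{claim}
\label{claim:G}
There is a module $\cG$ on $Z$ with $s(\cG)=\bar c$.
\end{claim}

\begin{proof}
Let $\cN=E\times^\sT\sN$, a vector bundle on $Z$. The bundle $E\to Z$ is Zariski
locally trivial and $\cF$ is equivariant. So the pullback of $\cF$ to $E\times\sN$
descends, after a shift, to a module $\cF'$ on $\cN$. The graded pieces of its Hodge
filtration are the sheaves induced by those of $\cF$. Therefore $s(\cF')$ is the
pullback of $\bar c$ to $\cN$.

Each positive root is a nonnegative combination of simple roots, so $\cN$ is globally
generated. The evaluation map $H^0(Z,\cN)\times Z\to\cN$ is then a submersion. By
generic smoothness, a general section $\sigma:Z\to\cN$ is transverse to $\cF'$. By
(H.2) we may take $\cG=\sigma^\circ\cF'$.
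\end{proof}

In each factor of $Z$ choose two hyperplanes $L_i$ and $L_i'$, both empty if $m_i=0$.
Let
\[
A=\prod_i(\PP^{m_i}\setminus L_i),\qquad A'=\prod_i(\PP^{m_i}\setminus L_i').
\]

\begin{claim}
\label{claim:extract}
For $m'\leq m$ we have
$\chi\bigl(\lambda_Z\,s(\Delta(A))\,s(\nabla(A'))\,\bar z^{\,m'}\bigr)
=(-1)^{|m|}\delta_{m,m'}$.
\end{claim}

\begin{proof}
Both sides are products over the factors of $Z$, so we may assume $Z=\PP^m$. The
Euler sequence gives $\lambda_Z=(1-qx)^{m+1}/(1-q)$. For a hyperplane $L$ we have
$\Omega^1_Z(\log L)\cong\cO(-1)^{\oplus m}$. Thus $\mC(A)=x(1-qx)^m$ and
$\mC_*(A')=(1-qx)^m$. By (H.4), we must compute $\chi$ of
\[
(1-q)\,x\,(x-1)^{m'}(1-qx)^{m-1-m'}.
\]
If $m'<m$, this is a linear combination of $x,x^2,\dots,x^m$, each of which has
$\chi=0$. If $m'=m$, then $(x-1)^m$ is $(-1)^m$ times the class of a point. The
remaining factors restrict to $1$ at that point.
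\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:series}]
The variety $Z$ is homogeneous. By Kleiman transversality, a general choice of the
$L_i$ makes $M_1:=\cG\odot\Delta(A)$ defined. A general choice of the $L'_i$ then
makes $M_1\odot\nabla(A')$ defined. Apply Lemma~\ref{lemma:twoaffine} with $Y$ a
point, $U_1=A$ and $U_2=A'$. It shows that the cohomology of $M_1\odot\nabla(A')$ is
a single mixed Hodge structure $H_m$. By (H.3), \eqref{eqn:cbar} and
Claims~\ref{claim:G} and~\ref{claim:extract},
\[
s(H_m)=(-1)^{|m|}\chi\bigl(\lambda_Z\,\bar c\;s(\Delta(A))\,s(\nabla(A'))\bigr)
=a_m(q).
\]
So $a_m\in\NN[q^{\pm1}]$. Since also $a_m\in\ZZ[q,(1-q)^{-1}]$, no negative power of
$q$ occurs.
\end{proof}

\subsection{The extreme coefficients}

Take $c=(-1)^rc_{u,v}^w$. By Theorem~\ref{thm:realizable} and
Proposition~\ref{prop:series}, it remains to bound the degree of $a_m$ and identify
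its extreme coefficients. At $q=0$ we have $z_i=e^{-\alpha_i}-1$ and
$c_{u,v}^w=K_{u,v}^w$. This identifies $a_m(0)$.

For the other end, let $\Lambda'$ be defined as $\Lambda$ is, with $q^{-1}$ in place
of $q$. Let $(\cdot)^\vee$ be the ring involution of $K$-theory that dualizes vector
bundles. The class $(-q)^{-d}\lambda_X$ is a unit of $K_\sT(X)\otimes\Lambda'$, with
value $[\omega_X]$ at $q^{-1}=0$. Hence $q^{\ell(u)}S^u$ lies in this ring. Use the
notation of Section~\ref{sec:problem} with $U=X^u_\circ$. By Grothendieck duality,
the value of $q^{\ell(u)}S^u$ at $q^{-1}=0$ is
\[
(-1)^{\ell(u)}\rho_*[\omega_{\overline U}(D)]\cdot[\omega_X]^{-1}
=\bigl(\rho_*[\cO(-D)]\bigr)^\vee=\bigl(\mC(X^u_\circ)|_{q=0}\bigr)^\vee .
\]
Exchange $\sB$ and $\sB^-$ in Proposition~\ref{prop:dual}. It shows that the classes
$\mC(X^u_\circ)|_{q=0}$ form the basis dual to $\{[\cO_{X_w}]\}$. This is the ideal
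sheaf basis \cite[Proposition~2.1]{GK}.

The class $q^{-\ell(w)}\mC(X_w^\circ)$ is a polynomial in $q^{-1}$. So
$q^{-r}c_{u,v}^w\in\Lambda'$ by \eqref{eqn:pairings}. These elements are the
structure coefficients of the classes $q^{\ell(u)}S^u$. Their values at $q^{-1}=0$
are therefore $(\widetilde K_{u,v}^w)^\vee$.

Put $y_i=qz_i$, so that $e^{-\alpha_i}=(1+q^{-1}y_i)/(1+y_i)$. This substitution
embeds $\Lambda'$ in $\ZZ[q^{-1},(1-q^{-1})^{-1}][[y_1,\dots,y_k]]$, and
\[
(-1)^rq^{-r}c_{u,v}^w=\sum_m q^{-r-|m|}a_m(q)\,y^m .
\]
Each coefficient is regular at $q=\infty$, so $\deg a_m\leq r+|m|$. At $q^{-1}=0$ we
have $y_i=e^{\alpha_i}-1=(e^{-\alpha_i}-1)^\vee$. This identifies the coefficient of
$q^{r+|m|}$ and completes the proof of Theorem~\ref{thm:main}.\qed

\subsection{The nonequivariant case}
\label{sec:special}

For $m=0$, the Hodge structure $H_0$ is the stalk of $\cF$ at a general $n\in\sN$, up
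to shift. Use proper base change and take Euler characteristics as in
Proposition~\ref{prop:dual}. We get
\[
a_0(1)=(-1)^r\chi_{\rm top}\bigl(X_w^\circ\cap X^u_\circ\cap nX^v_\circ\bigr).
\]
That this number is nonnegative is the sign rule of \cite{SSW}. For $r>0$,
Theorem~\ref{thm:main} bounds it below by $|K_{u,v}^w|+|\widetilde K_{u,v}^w|$, where
both coefficients are taken nonequivariantly.

\section{Proof of Theorems~\ref{thm:finite} and~\ref{thm:subvariety}: degenerating
one root at a time}
\label{sec:finite}

\begin{proposition}
\label{prop:finite}
Every realizable $c\in\Lambda$ has an expression of the form \eqref{eqn:finite}. In
type $A$ it has one of the form \eqref{eqn:typeA}.
\end{proposition}

Together with Theorem~\ref{thm:realizable}, this proves Theorem~\ref{thm:finite}.
Adding Proposition~\ref{prop:series} proves Theorem~\ref{thm:subvariety}.

\subsection{One root}

List $\Phi^+$ as $\beta_1,\dots,\beta_\nu$. Let $t_j$ be the corresponding coordinate
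function on $\sN$; it has weight $-\beta_j$. For $0\leq n\leq\nu$, let
$\sN_n={\rm Spec}\,\CC[t_1,\dots,t_n]$. We identify quasicoherent sheaves on $\sN_n$
with their global sections.

Call a filtered $\cD$-module {\bf admissible} if, after a shift of its filtration, it
is a filtered direct summand of one that underlies a mixed Hodge module. Let
$(\cM,F)$ be admissible on $\sN_n$, and put $t=t_n$. Let $V^\bullet\cM$ be the
Kashiwara--Malgrange filtration along $t=0$. It is decreasing, exhaustive and
discretely indexed by $\QQ$. The operator $t\partial_t-a$ is nilpotent on
$\cM^a:=\gr_V^a\cM$. Give $\cM^a$ the filtration induced by $F$. The following are
among the defining properties of mixed Hodge modules
(\cite[$\mathsection$3.2]{Saito88}, \cite[$\mathsection$2]{Saito90}; see
\cite{Schnell} for left modules). They pass to direct summands because $V^\bullet$ is
functorial.
\begin{itemize}
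\item[(V.1)] $t:F_pV^a\cM\to F_pV^{a+1}\cM$ is bijective for $a>-1$.
\item[(V.2)] $\partial_t:F_p\cM^a\to F_{p+1}\cM^{a-1}$ is bijective for $a<0$.
\item[(V.3)] For $-1\leq a\leq0$, the filtered module $\cM^a$ on $\sN_{n-1}$ is
admissible. Indeed it is a summand of the nearby or vanishing cycles.
\end{itemize}

Call $\cM$ {\bf graded} if it has a rational $\sT$-action that preserves $F$ and is
compatible with the action of $\sT$ on differential operators. In that case
$s(\cM)\in K_\sT({\rm pt})((q^{-1}))$ is defined as before. The filtration
$V^\bullet$ is unique, hence $\sT$-stable. So each $\cM^a$ is again graded.

\begin{claim}
\label{claim:onestep}
Let $\cM$ be admissible and graded on $\sN_n$. Put $x=e^{-\beta_n}$ and
$z=z_{\beta_n}$. Then
\[
s(\cM)=s(\cM^0)+qxz\;s(\cM^{-1})+x(1+qz)\sum_{-1<a<0}s(\cM^a).
\]
\end{claim}

\begin{proof}
Each $F_p\cM$ is a finitely generated graded $\CC[t_1,\dots,t_n]$-module. Its weights
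lie in finitely many translates of $-\NN\Phi^+$, and its weight spaces are
finite-dimensional. So it has a formal character. Put
$\Ch(\cM):=\sum_p\ch(\gr^F_p\cM)\,q^{-p}$. Graded free resolutions give
\begin{equation}
\label{eqn:Ch}
s(\cM)=\Ch(\cM)\prod_{j\leq n}(1-e^{-\beta_j}).
\end{equation}
The same holds for $\cM^a$, with the product taken over $j<n$.

By (V.1), $F_pV^b\cM=t^bF_pV^0\cM$ for all $b\in\NN$. Hence a given weight does not
occur in $F_pV^b\cM$ once $b$ is large. Since $V^\bullet$ is also exhaustive, it
induces a finite filtration on each weight space of $F_p\cM$. Therefore
$\Ch(\cM)=\sum_{a}\Ch(\cM^a)$. By (V.1) and (V.2),
\[
\Ch(\cM^{a+1})=x\Ch(\cM^a)\quad(a>-1),\qquad
\Ch(\cM^{a-1})=(qx)^{-1}\Ch(\cM^a)\quad(a<0).
\]
Sum separately over the nonnegative integers, the negative integers and the
nonintegers. This gives
\[
\Ch(\cM)=\frac{\Ch(\cM^0)}{1-x}+\frac{\Ch(\cM^{-1})}{1-(qx)^{-1}}
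+\Bigl(\frac{x}{1-x}+\frac{1}{1-(qx)^{-1}}\Bigr)\sum_{-1<a<0}\Ch(\cM^a).
\]
Now apply \eqref{eqn:Ch} and the identity $(1-x)/(1-(qx)^{-1})=qxz$.
\end{proof}

\subsection{All roots}

Let $c=s(\cF)$, and let $\cM$ underlie $\cF$. For
$\ba=(a_1,\dots,a_\nu)\in[-1,0]^\nu$, form $\cM^\ba$ by taking $\gr_V^{a_j}$ along
$t_j=0$ for $j=\nu,\nu-1,\dots,1$ in turn. This is a filtered, finite-dimensional
representation of $\sT$. It is zero for all but finitely many $\ba$.

\begin{claim}
\label{claim:weight}
The only weight of $\sT$ that can occur in $\cM^\ba$ is $-\sum_ja_j\beta_j$.
\end{claim}

\begin{proof}
Since $\cF$ is equivariant, $\xi\in{\rm Lie}\,\sT$ acts on $\cM$ as the operator
$-\sum_j\beta_j(\xi)\,t_j\partial_{t_j}$. Each $t_j\partial_{t_j}$ preserves all the
successive filtrations $V^\bullet$. Up to and including its own step, it is a vector
field tangent to the hyperplane in question. After that step, it is an endomorphism
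of $\cD$-modules. So the formula for the action of $\xi$ remains valid on $\cM^\ba$.
There the operators $t_j\partial_{t_j}-a_j$ commute and are nilpotent.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
For each $\ba$ with $\cM^\ba\neq0$, let
\[
I=\{\beta_j:a_j=-1\},\qquad J=\{\beta_j:-1<a_j<0\},\qquad
\gamma=\sum_{\beta_j\in J}(1+a_j)\beta_j .
\]
Put $h_\ba(q)=\sum_p\dim(\gr^F_p\cM^\ba)\,q^{-p}$. By Claim~\ref{claim:weight},
\[
s(\cM^\ba)\prod_{\alpha\in I\cup J}e^{-\alpha}=h_\ba(q)\,e^{-\gamma}.
\]
In particular $\gamma$ lies in the root lattice. Applying Claim~\ref{claim:onestep}
$\nu$ times yields
\[
c=\sum_\ba q^{|I|}h_\ba(q)\,e^{-\gamma}
\prod_{\alpha\in I}z_\alpha\prod_{\alpha\in J}(1+qz_\alpha).
\]
This is \eqref{eqn:finite}, with coefficients in $\NN[q^{\pm1}]$.

Suppose the lowest power of $q$ in these coefficients is $q^{-b}$ with $b>0$.
Multiply by $q^b$, then set $q=0$ and every $e^{-\alpha_i}=2$. The left side becomes
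$0$, since $c\in\Lambda$. On the right every $z_\alpha$ becomes positive, so the sum
is positive. This is a contradiction. Hence the coefficients lie in $\NN[q]$.

Finally, assume $\sG$ has type $A$. For each $(J,\gamma)$ that occurs, the polytope
\[
\Bigl\{\theta\in[0,1]^J:\ \sum_{\alpha\in J}\theta_\alpha\alpha=\gamma\Bigr\}
\]
is nonempty. In the basis of simple roots, each positive root is a $0/1$-vector whose
$1$'s are consecutive. The defining matrix is therefore totally unimodular, and the
vertices of the polytope are integral. Thus $\gamma=\sum_{\alpha\in J'}\alpha$ for
some $J'\subseteq J$. By \eqref{eqn:weights},
\[
e^{-\gamma}\prod_{\alpha\in J}(1+qz_\alpha)
=\prod_{\alpha\in J'}(1+z_\alpha)\prod_{\alpha\in J\setminus J'}(1+qz_\alpha).
\]
Since $I\cap J=\emptyset$, expanding these products gives \eqref{eqn:typeA}.
\end{proof}

\end{document}
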